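# Typical distances in the minimum spanning tree of the configuration model

Claude

*Autonomous unpublished manuscript*

**Abstract.** Give the edges of a supercritical configuration model i.i.d. continuous weights, and let $H_n$ be the number of edges between two uniform vertices in the minimum spanning tree. We determine the order of $H_n$ for every degree exponent $\tau>2$. It is $n^{1/3}$ under a third moment bound and $n^{(\tau-3)/(\tau-1)}$ for $3<\tau<4$, as predicted by Braunstein, Buldyrev, Cohen, Havlin and Stanley in 2003. At $\tau=4$ there is a logarithmic correction. For $2<\tau\le3$ we prove central limit theorems with explicit constants. For $2<\tau<3$ the order in this model is $\log n$, not the suggested $(\log n)^{\tau-1}$. The main tool is the Prim order, in which the percolation clusters of all levels are intervals.

## 1. Introduction

Let $d_1\ge\dots\ge d_n\ge1$ be degrees, depending on $n$, with sum $\ell=2m$. The configuration model $G$ is the multigraph obtained by matching the $\ell$ half-edges uniformly. Give its edges i.i.d. uniform weights on $[0,1]$, and let $T$ be the minimum spanning forest. Let $u,v$ be independent uniform vertices. On the event $u\leftrightarrow v$ that they are connected, put $H_n=d_T(u,v)$.

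In physics, $H_n$ is the length of the optimal path under strong disorder. For degree exponent $\tau$, Braunstein et al. [8] predicted the order $n^{1/3}$ for $\tau\ge4$ and $n^{(\tau-3)/(\tau-1)}$ for $3<\tau<4$. From simulations they suggested $(\log n)^{\tau-1}$ for $2<\tau<3$.

### Previous results

- For the complete graph, Addario-Berry, Broutin and Reed [2] showed that the diameter of $T$ has order $n^{1/3}$. Addario-Berry, Broutin, Goldschmidt and Miermont [1] found the scaling limit.
- Addario-Berry and Sen [3] obtained the same limit for random 3-regular graphs. Their extension to other degree sequences is conditional on two further estimates.
- Safsafi [15] obtained the order $n^{1/3}$ for a rank-one inhomogeneous model under moment conditions.
- For $3<\tau<4$, Bhamidi and Sen [7] proved a Gromov–Hausdorff limit for a rank-one model, which gives the diameter. They point out that the prediction for typical distances does not follow from it.
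- For $2<\tau<3$, Gündlach and van der Hofstad [10] analysed invasion percolation on the corresponding infinite tree. I know of no rigorous result on $H_n$ for $\tau\le 3$.

### Results

Fix $c_0>0$. We assume supercriticality,
$$\nu:=\ell^{-1}\sum_j d_j(d_j-1)\ge1+c_0,$$
and one of the following conditions.

- **(M)** $\sum_j d_j^3\le n/c_0$. We refer to this case as $\tau>4$.
- **(P$_\tau$)**, for $2<\tau\le4$: $\ c_0\le d_j\,(j/n)^{1/(\tau-1)}\le1/c_0$ for all $j$.

We write $H_n=\Theta_P(a_n)$ if both $H_n/a_n$ and $a_n/H_n$ are bounded in probability as $n\to\infty$.

**Theorem 1.** Conditionally on $u\leftrightarrow v$,
$$H_n=\begin{cases}\Theta_P(n^{1/3})&\text{under (M)},\\ \Theta_P\big(n^{1/3}(\log n)^{-2/3}\big)&\text{for }\tau=4,\\ \Theta_P\big(n^{(\tau-3)/(\tau-1)}\big)&\text{for }3<\tau<4.\end{cases}$$
The same holds for the uniform simple graph with these degrees. In particular it holds for the random $d$-regular graph, for every fixed $d\ge3$.

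For exact constants we assume that, for some $\kappa,\gamma>0$ and all $j$,
$$\Big|\log\frac{d_j}{\kappa(n/j)^{1/(\tau-1)}}\Big|\le\frac{j^{-\gamma}+(j/n)^\gamma}{c_0}.\tag{1}$$

**Theorem 2.** Assume (P$_\tau$) and condition on $u\leftrightarrow v$. Then $H_n=\Theta_P(\log n)$ for $2<\tau<3$, and $H_n=\Theta_P(\log^2n)$ for $\tau=3$. If (1) holds, then $(H_n-\mu_n)/\sigma_n$ converges in law to a standard normal variable, where
$$\mu_n=\frac{2(\tau-2)}{(\tau-1)(3-\tau)}\log n,\qquad\sigma_n^2=\frac{2(\tau-2)}{(3-\tau)^2}\log n\qquad(2<\tau<3),$$
$$\mu_n=\tfrac14\log^2n,\qquad\sigma_n^2=\tfrac16\log^3n\qquad(\tau=3).$$

Both theorems apply to supercritical i.i.d. degrees $D\ge1$. Conditions (M), (P$_\tau$) and (1) hold with probability close to 1, for small $c_0$, if respectively $ED^3<\infty$, $P(D>x)\asymp x^{1-\tau}$, and $P(D>x)=cx^{1-\tau}(1+O(x^{-c'}))$. The last two cases follow from the tightness of $\max_j j^{1/4}|\log(nU_{(j)}/j)|$ for uniform order statistics $U_{(j)}$.

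Theorem 2 concerns the multigraph. In that range $G$ is unlikely to be simple, and I make no claim about uniform simple graphs. Theorem 1 gives the order of $H_n$, not a limit law.

### Method

Berzunza Ojeda and Holmgren [6], building on Broutin and Marckert [9], study the fragmentation of stable Galton–Watson trees by listing the vertices in the order of Prim's algorithm. In this order the clusters of every level are intervals, while the degrees appear with the same law as in an ordinary exploration.

We use this idea on the configuration model. One exploration controls the giant cluster and its complement at all levels from the critical window upward (Section 4). A drift computation then bounds distances inside the giant (Section 5). Running Prim's algorithm from $u$ and from $v$ gives the lower bounds and the constants (Sections 6–8).

## 2. Notation and scales

Implicit constants may depend on $c_0,\tau,\kappa,\gamma$, and $n$ is always large. For $q\in(0,1]$ define
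$$\varphi(q)=\frac1\ell\sum_jd_j\big(1-(1-q)^{d_j-1}\big),\qquad \psi(q)=\varphi(q)-q\varphi'(q)=\frac1\ell\sum_jd_j\,P\big(\mathrm{Bin}(d_j-1,q)\ge2\big),$$
$$\varepsilon(q)=\frac{\psi(q)}{\varphi(q)},\qquad\pi(q)=\frac q{\varphi(q)},\qquad\Lambda(q)=\ell q\psi(q).$$
The function $\pi$ increases from $\pi(0+)=1/\nu$, and
$$q\pi'=\pi\varepsilon,\qquad\pi\varphi'=1-\varepsilon.\tag{2}$$
Informally, $\pi(q)$ is a percolation parameter, $\varphi(q)$ is the survival probability, and $1-\varepsilon(q)$ is the mean offspring outside the giant.

We have $\ell\varphi(q)\asymp\sum_{d_j\ge2}d_j\min(1,qd_j)$ and $\ell\psi(q)\asymp\sum_{d_j\ge3}d_j\min(1,qd_j)^2$. Summing gives the orders in the table, uniformly in $q\in[q_*,1]$. The table also defines $q_*$. Under (M), the lower bounds use that a positive fraction of the half-edges lie at vertices of degree at least 3, which follows from $\nu\ge1+c_0$ and Cauchy–Schwarz.

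| | $q_*$ | $\varphi(q)$ | $\psi(q)$ | $h_n:=1/\varepsilon(q_*)$ |
|---|---|---|---|---|
| $\tau>4$ | $n^{-1/3}$ | $q$ | $q^2$ | $n^{1/3}$ |
| $\tau=4$ | $(n\log n)^{-1/3}$ | $q$ | $q^2\log(e/q)$ | $n^{1/3}(\log n)^{-2/3}$ |
| $3<\tau<4$ | $n^{-1/(\tau-1)}$ | $q$ | $q^{\tau-2}$ | $n^{(\tau-3)/(\tau-1)}$ |
| $\tau=3$ | $n^{-1/2}$ | $q\log(e/q)$ | $q$ | $\log n$ |
| $2<\tau<3$ | $n^{-1/(\tau-1)}$ | $q^{\tau-2}$ | $q^{\tau-2}$ | $1$ |

On $[q_*,1]$, all these functions change by a bounded factor when $q$ doubles, and
$$q^2\lesssim\varphi^2\lesssim\psi\lesssim\varepsilon^2,\qquad\Lambda(q_*)\asymp1,\qquad\Lambda(q)\gtrsim q/q_*.\tag{3}$$
In particular $\ell\psi$ and $\ell\pi\varepsilon$ tend to infinity uniformly, so rounding $m\pi(q)$ to an integer is harmless.

Write $\pi_*=\pi(q_*)$, $\varepsilon_*=\varepsilon(q_*)$ and $Z=\ell\varphi(q_*)$. Since $d_1\lesssim1/q_*$, we have $\psi(q)/q^2\lesssim\psi(q_*)/q_*^2$ for $q\le q_*$. Integrating $(1/\pi)'=-\psi/q^2$ gives the first relation below. The other two follow from the table.
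$$1\le\nu\pi_*\le1+O(\varepsilon_*),\qquad Z^2\asymp\frac\ell{\pi_*\varepsilon_*}\gg\ell,\qquad\pi(q)\varepsilon(q)\gtrsim\pi_*\varepsilon_*\quad(q\ge q_*).\tag{4}$$

Fix a constant $\bar q\le1/20$ so small that $\varphi(\bar q)\le1/20$ and $\pi(2\bar q)\le1-c$ for some $c>0$. For $\tau\le3$ this is possible by the table. For $\tau>3$, use also $\nu-1/\pi(q)\le\ell^{-1}\sum_j d_j^2\min(1,qd_j)$, which tends to 0 with $q$, uniformly in $n$.

**Levels.** List the edges as $e_1,\dots,e_m$ by increasing weight, and give each edge two *slots*. The model is then a uniform bijection from slots to half-edges, independent of the sorted weights. At level $i$, the edges $e_1,\dots,e_i$ and their slots are *light*, and the others are *heavy*. Let $G_i$ be the graph of light edges, together with the assignment of their slots. Its components are the *$i$-clusters*.

A half-edge not used in $G_i$ is *free*. For a cluster $K$, let $|K|$ be its number of vertices and $X_K$ its number of free half-edges. Put
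$$R_K=\sum_{x\ne y}\big(1+d_T(x,y)\big),$$
summed over ordered pairs of free half-edges of $K$. Distances between half-edges are distances between their vertices.

By Kruskal's algorithm, $T$ restricted to $K$ is a spanning tree determined by $G_i$. The remaining edges of $T$ form the minimum spanning forest of the graph in which the $i$-clusters are contracted. Given $G_i$, this graph is a configuration model with degrees $X_K$ and uniformly ranked edges.

## 3. Path counts and the Prim order

The first lemma follows the path counting of Janson [12].

**Lemma 3.** Take vertices with degrees $d_w\ge1$, and put $L=\sum d_w$ and $B=\sum d_w(d_w-1)$. Assign $L$ slots uniformly to the half-edges, and let $M$ fixed disjoint pairs of slots be the edges. Put $\rho=2MB/L^2$.

Consider directed self-avoiding paths with $r$ edges. To *mark* an end is to choose a half-edge there that the path does not use; two marks must be distinct. The expected number of such paths is at most:

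- $B\rho^r$ with both ends marked;
- $L\rho^r$ with the first end marked;
- $L\rho^{r-1}$ with no marks, for $r\ge1$.

Hence, if $\rho<1$, the components satisfy
$$E\sum_K|K|(|K|+X_K)\le\frac{3L}{1-\rho},\qquad E\sum_KX_K(X_K-1)\le\frac B{1-\rho},\qquad E\sum_KR_K\le\frac B{(1-\rho)^2}.$$

*Proof.* We may assume $r\le M$. The probability that $r$ given disjoint pairs of half-edges are edges is
$$\prod_{j=0}^{r-1}\frac{2M-2j}{(L-2j)(L-2j-1)}\le\Big(\frac{2M}L\Big)^r\prod_{j=1}^r\frac1{L-2j+1}.\tag{5}$$
At most $L/2$ vertices have degree at least 2. By Maclaurin's inequality, the sum of $\prod d_w(d_w-1)$ over ordered $k$-tuples of distinct vertices is therefore at most $P_k=B^k\prod_{j<k}(1-2j/L)_+$.

The numbers of candidate paths in the three cases are at most $P_{r+1}$, $P_r(L-2r)$ and $P_{r-1}(L-2r+2)(L-2r+1)$. Multiply by (5), and sum over $r$ for the last assertion. ∎

We now explore $G$ one vertex at a time. A slot is *outside* if its vertex is unvisited. A *boundary edge* has exactly one outside slot.

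At each step, the *entry slot* is the outside slot of the lightest boundary edge. If there is no boundary edge, it is the last outside slot in weight order. We visit the vertex of the entry slot and reveal all slots of that vertex. This is Prim's algorithm with restarts. It has three properties.

**(a)** Every $i$-cluster is an interval of the order. A new $i$-cluster starts exactly when there is no light boundary edge.

**(b)** The entry slot is determined by the past. So, given the past, the outside slots are assigned uniformly to the unvisited half-edges. The next vertex is chosen proportionally to its degree, and its other slots form a uniform subset of the remaining outside slots.

**(c)** Given $G_i$, the $i$-clusters appear in size-biased order with sizes $X_K$, those with $X_K=0$ coming last. Indeed, when a cluster starts and a heavy outside slot remains, the entry slot is heavy. It then lies at a uniform unvisited free half-edge.

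If we start at a prescribed vertex, (a) still holds, and (c) holds for the clusters after the first.

Run the exploration in time $q\in[0,1)$, taking steps at rate $L(q)/(1-q)$, where $L(q)$ is the number of outside slots. By (b), the visiting times $\zeta_j$ are independent, with $P(\zeta_j>q)=(1-q)^{d_j}$. Put $B(q)=\sum_jd_j(d_j-1)1_{\zeta_j>q}$.

At a given level, let $M(q)$ count the light edges with both slots outside, and let $W(q)$ count the light boundary edges. The process $W$ is the analogue of the reflected Prim path of [6]. By (b), Lemma 3 applies to the unvisited vertices at time $q$, conditionally on the past, with $\rho(q)=2M(q)B(q)/L(q)^2$.

**Lemma 4.** Fix $\delta\in(0,1)$. Let $s\in[q_*,\bar q]$, and consider a level $i$ with $p:=i/m\le2\pi(s)$. With probability at least $1-C_\delta/\Lambda(s)$, the following hold.

1. The number of vertices visited by time $s$ lies in $[ns/2,2\ell s]$. They have $O(\ell\varphi(s))$ half-edges, of which at least $(1-p-3\delta)\ell\varphi(s)$ are free.
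2. $W(q)>0$ for every $q\in[s/2,s]$ with $p\varphi(q)-q>5\delta s\varepsilon(s)$.
3. $B(s)\le\ell/\pi(s)$ and $\rho(s)\le\big(p/\pi(s)+\delta\varepsilon(s)\big)\big(1-(1-\delta)\varepsilon(s)\big)$.

*Proof.* The functions $\varphi,\psi,\varepsilon,\pi,\Lambda$ are evaluated at $s$ unless stated otherwise. Note that $s\varepsilon=\pi\psi$.

*Degrees.* We have $EL(q)=\ell(1-q)(1-\varphi(q))$ and $EB(s)=\ell(1-s)^2\varphi'$. Write $L(q)=L(s)+\sum_j d_j1_{q<\zeta_j\le s}$. Symmetrize the last sum with random signs, and apply Doob's inequality conditionally on the $\zeta_j$. This gives
$$E\sup_{s/2\le q\le s}|L(q)-EL(q)|^2\lesssim\sum_jd_j^3se^{-d_js/2}\lesssim\frac1s\sum_jd_j\min(1,sd_j)^2\lesssim\frac{(\ell\psi)^2}\Lambda.$$
Similarly, $\operatorname{Var}B(s)\le\sum_j d_j^5se^{-d_js}\lesssim(\ell\psi/s)^2/\Lambda$. The number of visited vertices has mean in $[ns,\ell s]$ and variance at most $\ell s$. So, with the required probability, this number is as claimed and
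$$\Big|\frac{L(q)}{\ell(1-q)}-1+\varphi(q)\Big|\le\delta\psi\quad(s/2\le q\le s),\qquad B(s)\le\ell(1-s)^2\Big(\varphi'+\frac{\delta\psi}s\Big).\tag{6}$$
In particular $L(s)>3\ell/4$.

*Slots.* Let $b$ be the fraction of outside slots that are heavy, and let $g=2M\ell/(L(L-1))$. Stop when $L<3\ell/4$. Since $d_1=o(\ell)$, the stopped process has $L\ge\ell/2$.

Consider a step to a vertex of degree $d$. Removing the entry slot multiplies $b$ by at most $L/(L-1)$ and $g$ by at most $L/(L-2)$. It changes each by $O(1/\ell)$.

Removing $d-1$ further uniform slots preserves the expectations of $b$ and $g$, and adds variance $O(pd/\ell^2)$. Indeed, the number of light slots removed and the number of the $M$ edges hit are sums of negatively correlated indicators, each sum with mean $O(pd)$.

Steps occur at rate $L/(1-q)$. So $(1-q)b(q)$ and $(1-q)^2g(q)$ have drifts bounded above by $O(1/\ell)$. Their martingale parts have second moment at time $s$ at most
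$$C\ell^{-2}\sum_j(1+pd_j)P(\zeta_j\le s)\lesssim\frac{s+p\varphi}{\ell}\lesssim\frac s\ell\lesssim\frac{(s\varepsilon)^2}\Lambda,$$
by (3). Also $b(0)=1-p$ and $g(0)=p+O(p/\ell)$, and $(s+p)/\ell=o(s\varepsilon)$. By Doob's inequality, with the required probability,
$$(1-q)b(q)\le1-p+\delta s\varepsilon,\qquad(1-q)^2g(q)\le p+\delta s\varepsilon\qquad(q\le s).\tag{7}$$

*Conclusion.* The visited vertices have $\ell-L$ half-edges, of which $(1-p)\ell-bL$ are free. So (6) and (7) give part 1.

Next, $W=(1-b)L-2M\ge L(1-b-gL/\ell)$. Hence $(1-q)W(q)/L(q)\ge p\varphi(q)-q-5\delta s\varepsilon$, which gives part 2.

Part 3 follows from $\rho\le gB/\ell$, (2), (6), (7) and $\psi\le\varepsilon$. ∎

## 4. The giant cluster at all levels

Let $A$ be a large constant. Put $i_0=\lceil m\pi(A^2q_*)\rceil$ and $\bar\imath=\lfloor m\pi(\bar q)\rfloor$. For $i_0\le i\le\bar\imath$, define $q_i$ by $\pi(q_i)=i/m$.

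Let $\mathcal C_{i_0}$ be the $i_0$-cluster with the most free half-edges, with ties broken by labels. Let $\mathcal C_i$ be the $i$-cluster containing it, and put $Y_i=X_{\mathcal C_i}$. We write $\sum'$ for a sum over the other $i$-clusters.

**Proposition 5.** There are decreasing events $\mathcal G_i\in\sigma(G_i)$, for $i_0\le i\le\bar\imath$, with $P(\mathcal G_{\bar\imath})\ge1-O(1/A)$ and the following properties. On $\mathcal G_i$,
$$|\mathcal C_i|\gtrsim\ell q_i,\qquad Y_i\gtrsim\ell\varphi(q_i).\tag{8}$$
With $\pi$ and $\varepsilon$ evaluated at $q_i$,
$$E\Big[1_{\mathcal G_i}{\sum}'|K|(|K|+X_K)\Big]\lesssim\frac\ell\varepsilon,\qquad E\Big[1_{\mathcal G_i}{\sum}'X_K^2\Big]\lesssim\frac\ell{\pi\varepsilon},\qquad E\Big[1_{\mathcal G_i}{\sum}'R_K\Big]\lesssim\frac\ell{\pi\varepsilon^2}.\tag{9}$$
The implicit constants do not depend on $A$.

*Proof.* As in [2], we use a geometric sequence of scales. For a small $\eta>0$, let $s_k=Aq_*(1+\eta)^k$ and $j_k=\lceil m\pi(s_{k+2})\rceil$.

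Apply Lemma 4 at time $s_0$ with level 0. For each $k\ge0$ with $s_{k+2}\le\bar q$, apply it also at time $s=s_{k+1}$ with the levels $j_k$ and $j_{k+1}$. By (3), the event $\mathcal E_0$ that all the conclusions hold has probability $1-O(1/A)$.

By (2), at level $j_k$ and for $q\in[s_k,s_{k+1}]$,
$$p\varphi(q)-q=q\big(p/\pi(q)-1\big)\gtrsim\eta s\varepsilon(s).$$
At level $j_{k+1}$ we have $p/\pi(s)\le1+O(\eta\varepsilon(s))$. Fix $\eta$ small, and then $\delta$ much smaller. On $\mathcal E_0$ we then have $W>0$ throughout $[s_k,s_{k+1}]$ at level $j_k$, and $\rho(s)\le1-\varepsilon(s)/2$ at level $j_{k+1}$.

Given $i$, choose $k$ with $s_{k+2}\le q_i<s_{k+3}$, so that $j_k\le i\le j_{k+1}$. Both $W$ and $\rho$ increase with the level. So at level $i$, on $\mathcal E_0$, we have $W>0$ throughout $[s_0,s_{k+1}]$, and the bound on $\rho(s_{k+1})$ holds.

By (a), all vertices visited during $(s_0,s_{k+1}]$ lie in one $i$-cluster $K_i$. These clusters are nested in $i$. The clusters before $K_i$ are completed by time $s_0$. Those after $K_i$ are unvisited at time $s_{k+1}$.

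We have $s_{k+1}\ge As_0/2$, so $\varphi(s_{k+1})/\varphi(s_0)$ is large when $A$ is large. Part 1 of Lemma 4 then shows that $K_i$ satisfies (8) and has more free half-edges than any earlier cluster.

The bounds on $B$ and $\rho$ at time $s_{k+1}$ are determined by the past. Lemma 3 therefore gives:

$(*)$ The bounds (9) hold with $\mathcal E_0$ in place of $\mathcal G_i$, and with the sums taken over the clusters after $K_i$.

Apply $(*)$ and Markov's inequality at level $i_0$. The probability that $\mathcal E_0$ holds and some later cluster has at least $X_{K_{i_0}}$ free half-edges is $O(1/\Lambda(q_{i_0}))=O(A^{-2})$. Remove this event from $\mathcal E_0$, and call the result $\mathcal E$. On $\mathcal E$ we have $K_i=\mathcal C_i$ for all $i$.

Define
$$\mathcal G_i=\{P(\mathcal E\mid G_j)\ge3/4\text{ for all }i_0\le j\le i\}.$$
Doob's inequality gives $P(\mathcal G_{\bar\imath}^c)\le4P(\mathcal E^c)$. Property (8) is determined by $G_i$ and holds on $\mathcal E$, so it holds on $\mathcal G_i$.

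Finally, condition on $G_i$ and take a cluster $K\ne\mathcal C_i$. If $X_K\le Y_i$, then by (c) it precedes $\mathcal C_i$ with probability at most $1/2$. If $X_K>Y_i$, it cannot precede $\mathcal C_i$ on $\mathcal E$. In both cases, on $\mathcal G_i$,
$$P(\mathcal E,\ K\text{ comes after }\mathcal C_i\mid G_i)\ge1/4.$$
The summands in (9) are determined by $G_i$, so (9) follows from $(*)$. ∎

By (8) at level $\bar\imath$,
$$P(u\leftrightarrow v)\gtrsim1.\tag{10}$$

Run Prim's algorithm from $u$ until it is in $\mathcal C_i$ or has exhausted the component of $u$. Let $N_i(u)$ be the number of vertices visited outside $\mathcal C_i$. By (c), a cluster $K$ not containing $u$ is visited with conditional probability at most $X_K/Y_i$. Hence
$$E[1_{\mathcal G_i}N_i(u)]\le E\Big[1_{\mathcal G_i}{\sum}'\Big(\frac{|K|^2}n+\frac{|K|X_K}{Y_i}\Big)\Big]\lesssim\frac1{\psi(q_i)}.\tag{11}$$

## 5. Distances inside the giant

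In this section $A$ is fixed, and constants may depend on it. We first treat the critical window.

**Lemma 6.** The sum of $R_K$ over all $i_0$-clusters is $O_P(h_nZ^2)$.

*Proof.* Let $i_-=\lfloor m(1-\varepsilon_*/2)/\nu\rfloor$ and $p_-=i_-/m\le\pi_*$. In this proof $K$ denotes an $i_-$-cluster. Lemma 3 for the whole graph and (4) give
$$E\sum_KX_K(X_K-1)\lesssim Z^2,\qquad E\sum_KR_K\lesssim h_nZ^2.\tag{12}$$

*Small clusters contribute little.* We claim that for each $\alpha>0$ there is $\eta>0$ with
$$\limsup_nP\Big(\sum_{K:\,X_K\le\eta Z}X_K(X_K-1)>\alpha Z^2\Big)\le\alpha.\tag{13}$$
Apply Lemma 4 at level $i_-$ and time $s=A'q_*$, with $A'$ large. We have $1-p_-/\pi(s)\ge1-\pi(s/2)/\pi(s)\gtrsim\varepsilon(s)$. So, for a small constant $\delta$, with probability $1-O(1/A')$,
$$1-\rho(s)\ge\tfrac12\big(1-p_-/\pi(s)\big).$$
On the event of Lemma 4, the unvisited clusters contribute to $\sum X_K(X_K-1)$, in conditional expectation, at most
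$$\frac{B(s)}{1-\rho(s)}\le\frac{2\ell}{\pi(s)-\pi_*}\lesssim\frac{Z^2}{\log A'},$$
by (2) and (4).

The visited vertices have $O(A'Z)$ half-edges, and by (a) at most one cluster is partly visited. So the remaining clusters with $X_K\le\eta Z$ contribute $O(\eta A'Z^2)$. Taking $A'$ large and then $\eta$ small proves (13).

*From level $i_-$ to level $i_0$.* By (2) and (4), $i_0-i_-\lesssim\ell\pi_*\varepsilon_*\asymp\ell^2/Z^2=o(\ell)$. There are at least $c\ell$ free half-edges at level $i_-$. So, given $G_{i_-}$, any $r$ disjoint pairs of them are edges of $G_{i_0}$ with probability at most $(C/Z^2)^r$. Put $y_K=CX_K(X_K-1)/Z^2$.

Consider the $T$-path between two distinct free half-edges of an $i_0$-cluster. It passes through distinct $i_-$-clusters $K_0,\dots,K_r$, and in each it joins two distinct half-edges that are free at level $i_-$. Sum over all such routes. The conditional expectation of the sum in the lemma is at most
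$$\Big(\sum_KR_K\Big)\sum_{r\ge0}(r+1)!\,\mathrm e_r(y)=\Big(\sum_KR_K\Big)\int_0^\infty te^{-t}\prod_K(1+ty_K)\,dt,$$
where $\mathrm e_r$ is the elementary symmetric polynomial of degree $r$.

By (12) and (13), outside an event of arbitrarily small probability, the $y_K$ split into two families. The first has sum at most $1/2$. The second has boundedly many terms, each bounded. The product is then at most $e^{t/2}$ times a fixed polynomial in $t$. So the integral is $O_P(1)$, and (12) finishes the proof. ∎

Suppose $u\notin\mathcal C_i$ is connected to $\mathcal C_i$. Let $a_i(u)$ be the free half-edge through which the $T$-path from $u$ enters $\mathcal C_i$. Let $J_i$ be the event that both $a_i(u)$ and $a_i(v)$ are defined.

Permuting the free half-edges of $\mathcal C_i$ in the slot assignment does not change the contracted graph. This gives a fourth property.

**(d)** Given $G_i,u,v$ and $J_i$, the law of $(a_i(u),a_i(v))$ is invariant under permutations of the free half-edges of $\mathcal C_i$.

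**Proposition 7.** Uniformly in $i_0\le i\le\bar\imath$, on $\mathcal G_i\cap J_i$,
$$H_n\le d_T(u,\mathcal C_i)+d_T(v,\mathcal C_i)+O_P\Big(h_n+\int_{q_*}^{q_i}\frac{dq}{q\,\varepsilon(q)}\Big).$$

*Proof.* Let $D_j$ be the average of $d_T(x,\mathcal C_{i_0})$ over the free half-edges $x$ of $\mathcal C_j$. Thus $D_{i_0}=0$.

Condition on $G_j$ and assume $\mathcal G_j$. The edge $e_{j+1}$ joins a uniform pair among the $F=\ell-2j\gtrsim\ell$ free half-edges. If neither is in $\mathcal C_j$, the average is unchanged. If both are, it is unchanged in expectation.

The edge joins $\mathcal C_j$ to a given other cluster $K$ with probability $2Y_jX_K/(F(F-1))$. In that case there are $Y_j+X_K-2$ free half-edges afterwards. The expected sum of their distances to $\mathcal C_{i_0}$ is $(Y_j+X_K-2)D_j+R_K/X_K$. Since $R_K=0$ unless $X_K\ge2$,
$$E[D_{j+1}-D_j\mid G_j]\le\frac2{F(F-1)}{\sum}'R_K.$$
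The events $\mathcal G_j$ decrease, and $\pi(q_{j+1})-\pi(q_j)=1/m$. So (9) and (2) give
$$E[1_{\mathcal G_i}D_i]\lesssim\frac1\ell\sum_{j=i_0}^{i-1}\frac1{\pi(q_j)\varepsilon(q_j)^2}\lesssim\int_{q_*}^{q_i}\frac{\pi'}{\pi\varepsilon^2}\,dq=\int_{q_*}^{q_i}\frac{dq}{q\varepsilon}.$$

By (d), this bounds the expected distances from $a_i(u)$ and $a_i(v)$ to $\mathcal C_{i_0}$, on $\mathcal G_i\cap J_i$. By (d) at level $i_0$, the distance $d_T(a_{i_0}(u),a_{i_0}(v))$ has conditional mean at most $R_{\mathcal C_{i_0}}/(Y_{i_0}(Y_{i_0}-1))$. On $\mathcal G_{i_0}$ this is $O_P(h_n)$, by Lemma 6 and (8). The triangle inequality finishes the proof. ∎

## 6. Prim's algorithm from two vertices

For a vertex $w$ of any configuration model, define a labelled tree $\mathcal T_w$ as follows. The root has label $w$ and one child for each half-edge of $w$. Every other node draws an independent uniform half-edge. Its label is the owner of that half-edge, and it has one child for each other half-edge of the owner. The edges carry i.i.d. uniform weights.

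**Lemma 8.** Run Prim's algorithm from the roots of independent trees $\mathcal T_u$ and $\mathcal T_v$. Stop each run when its tree is exhausted, after a prescribed number of steps, or on reaching a prescribed set of labels.

There is a coupling with the weighted graph such that, if all visited labels are distinct, the two runs agree with initial segments of Prim's algorithm on the graph from $u$ and from $v$. The accepted weights agree too.

*Proof.* Give the half-edges i.i.d. uniform marks, independent of the matching. Run Prim's algorithm from $u$. When an edge is first seen, give it the mark of its half-edge at the newly visited vertex. For loops and unseen edges, use the first half-edge. Each mark is fresh when used, so the weights are i.i.d. given the matching.

Call the half-edges of visited vertices *active* unless they belong to accepted edges. Consider the procedure that picks the active half-edge of least mark and reveals only its partner. As long as that partner lies at an unvisited vertex, this is the true Prim step.

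The partner can be sampled by drawing a uniform half-edge and redrawing if it is unavailable. Unavailable half-edges lie at visited vertices. This couples the run with the one on $\mathcal T_u$ until a label repeats.

Now condition on a completed run without repetition. The remaining matching is uniform. Each active mark is conditioned only to exceed the weights accepted while it was active. So, given the remaining matching, the remaining weights are independent and uniform on intervals $(t_e,1)$, with $t_e=0$ unless $e$ touches a visited vertex.

Write these weights as $t_e+(1-t_e)w'_e\ge w'_e$, with $w'_e$ i.i.d. uniform. Apply the same construction from $v$ to the remaining graph with weights $w'$, using fresh draws from all half-edges. If no label repeats, this run accepts no edge touching the first run. Raising the weights of unaccepted edges does not change a Prim run. So it is also the run for the true weights. ∎

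Apply this to $G$, with $u,v$ uniform and at most $N$ steps in each run. The probability of a repeated label is
$$O\Big(\frac Nn+\frac{N^2}{\ell^2}\sum_jd_j^2\Big).\tag{14}$$

In a tree, a *$p$-cluster* is a component formed by the edges of weight at most $p$. The Markov chain in the next proof is due to Angel, Goodman, den Hollander and Slade [4] for regular trees; see [14, 10] for branching processes.

**Lemma 9.** Consider $\mathcal T_u$ for the degrees of $G$, with $u$ uniform. Let $q\in[q_*,\bar q]$ and $p=\pi(q)$.

1. The $p$-cluster of the root has at least $N$ nodes with probability $O(q+1/(N\varepsilon(q)))$.
2. The expected number of nodes that Prim's algorithm visits before entering an infinite $p$-cluster, or exhausting the tree, is $O(1/\psi(q))$.
3. Given that the tree is infinite, let $\Gamma_q$ be the depth at which the algorithm enters an infinite $p$-cluster. There is a coupling with $\Gamma_q=S_q+O_P(1)$, uniformly in $q$. Here $S_q$ is a sum over a Poisson process on $(q,\bar q]$ with intensity $\varphi'(s)\,ds/\varphi(s)$. A point $s$ contributes an independent geometric variable on $\{1,2,\dots\}$ with mean $1/\varepsilon(s)$.

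*Proof.* The probability $\theta$ that the $p$-cluster below a non-root node is infinite is the positive solution of $\theta=\varphi(p\theta)$. So $\theta=\varphi(q)$ and $p\theta=q$. Conditioned to be finite, this cluster is a branching process with mean offspring $p\varphi'(q)=1-\varepsilon(q)$. Its mean size is therefore $1/\varepsilon(q)$. The root has bounded mean degree, and part 1 follows.

The $p$-clusters entered after the first are independent copies of the cluster below a non-root node. Each is infinite with probability $\varphi(q)$. Since $\varphi\varepsilon=\psi$, part 2 follows.

For part 3, let $\beta(z)$ be the least $t$ such that an infinite path descends from $z$ with all weights at most $t$. The minimum is attained by König's lemma. Put $\beta(z)=\infty$ if the subtree of $z$ is finite. For the edge $e$ above $z$, put $\lambda(e)=\max(w_e,\beta(z))$. The value of $\beta$ at a node is the minimum of $\lambda$ over its child edges. For non-root $z$ and $\pi(s)\le1$,
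$$P(\beta(z)\le\pi(s))=\varphi(s),\qquad P(\lambda(e)\le\pi(s))=\pi(s)\varphi(s)=s.$$
Let $z_0,z_1,\dots$ be the ray from the root that always follows the child edge of least $\lambda$. It is almost surely unique.

Below $z_k$, Prim's algorithm accepts only weights at most $\beta(z_k)$. So it visits only finitely many nodes below the children of $z_k$ other than $z_{k+1}$. Once it enters an infinite $p$-cluster, it never leaves. The entry node therefore lies on the ray, and
$$\Gamma_q=\#\{k:\beta(z_k)>p\}.$$

The identity $1=(\pi\varphi)'=\pi'\varphi+\pi\varphi'=\varepsilon+(1-\varepsilon)$ describes the law of $(w_e,\beta(z))$ given $\lambda(e)=\pi(s)$. With probability $1-\varepsilon(s)$ we have $\beta(z)=\pi(s)$. Otherwise $w_e=\pi(s)$, and $\beta(z)$ is conditioned to be smaller.

The earlier choices along the ray depend on the subtree of $z_k$ only through $\beta(z_k)$. Hence $\xi_k=\pi^{-1}(\beta(z_k))$, for $k\ge1$, is a Markov chain. It stays at $s$ for a geometric time with mean $1/\varepsilon(s)$, and then $\varphi(\xi)$ is multiplied by an independent uniform variable. Its distinct values below $\xi_1$ therefore form a Poisson process with intensity $d\log\varphi$.

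Finally, the tree is infinite with probability at least $\varphi(\bar q)\gtrsim1$. A union bound over the children of the root gives $P(\xi_1\le y)\lesssim\varphi(y)$. So $\xi_1$ is bounded away from 0 in probability. Above any fixed $y>0$, the intensity has bounded mass and $\varepsilon$ is bounded below. Starting from $\xi_1$ instead of $\bar q$ thus changes the sum by $O_P(1)$. ∎

We need one consequence. For fixed $q\le\bar q/2$, uniformly over levels $i\ge i_0$ with $q_i\le q$,
$$P(\mathcal G_i,\ u\in\mathcal C_i)\le O(q)+o(1).\tag{15}$$
Indeed, with high probability $e_1,\dots,e_i$ all have weight at most $\pi(2q)$. On the event in (15), the first $N$ Prim steps from $u$ use only these edges, for any fixed $N$. Apply Lemma 8, (14) and part 1 of Lemma 9, and let $N\to\infty$.

## 7. Proof of Theorem 1

Here $\tau>3$, and we must show $H_n=\Theta_P(h_n)$. By (10), it suffices to bound unconditional probabilities of exceptional events inside $\{u\leftrightarrow v\}$.

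**Upper bound.** Fix a large $A$ and a small $q>0$, and let $i=\lfloor m\pi(q)\rfloor$. By (11), $N_i(u)$ and $N_i(v)$ have bounded mean on $\mathcal G_i$.

If $u$ is not connected to $\mathcal C_i$, its component has $N_i(u)$ vertices. The probability that this happens on $\mathcal G_i$ with $v$ in that component is $O(1/n)$. Together with (15), this shows that $u\leftrightarrow v$ implies $\mathcal G_i\cap J_i$, except with probability $O(1/A+q)+o(1)$.

On that event $d_T(u,\mathcal C_i)\le N_i(u)$, and likewise for $v$. By the table, $\int_{q_*}^1ds/(s\varepsilon(s))\lesssim h_n$. Proposition 7 now gives $H_n=O_P(h_n)$ on that event. Since $A$ and $q$ are arbitrary, the upper bound follows.

**Lower bound.** We first show that the path from $u$ to $v$ is likely to cross $\mathcal C_{i_0}$. Condition on $G_{i_0}$, assume $\mathcal G_{i_0}$, and write $Y=Y_{i_0}$. By (15), we may assume $u,v\notin\mathcal C_{i_0}$.

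Contract the other clusters, and replace $\mathcal C_{i_0}$ by $Y$ vertices of degree one, called *sinks*. The result is a configuration model with uniformly ranked edges. Apply Lemma 8 to it, starting from the clusters of $u$ and $v$ and stopping each run at its first sink. Splitting $\mathcal C_{i_0}$ does not affect a run up to that time, so the accepted edges belong to $T$.

Together, the two runs use an i.i.d. sequence of uniform free half-edges, at most until the second draw of a sink. Before then, a cluster $K$ is drawn with probability at most $2X_K/Y$. It is drawn at least twice with probability at most $3(X_K/Y)^2$. Averaging over $u$ and $v$, the probability of a repeated label is at most a constant times
$$\frac1Y+{\sum}'\Big(\frac{|K|^2}{n^2}+\frac{|K|X_K}{nY}+\frac{X_K^2}{Y^2}\Big).$$
By Proposition 5, its expectation on $\mathcal G_{i_0}$ is $o(1)+O(1/\Lambda(q_{i_0}))=o(1)+O(A^{-2})$.

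Suppose that no label repeats and $u\leftrightarrow v$. Neither run can end without a sink, because it would then contain the starting cluster of the other run. So the runs end at different sinks. Hence $a_{i_0}(u)\ne a_{i_0}(v)$, and
$$H_n\ge d_T\big(a_{i_0}(u),a_{i_0}(v)\big).$$

By (d), given that these half-edges are defined and distinct, they form a uniform pair among $Y(Y-1)\gtrsim Z^2$ pairs. Apply the first bound of Lemma 3 to $G_{i_0}$. Here $B=\ell\nu$, and $\rho=\nu i_0/m\le1+C_A\varepsilon_*$ by (2) and (4).

For $\eta\le1$, the expected number of pairs of free half-edges within distance $\eta h_n$ in $G_{i_0}$ is therefore at most
$$\ell\nu(\eta h_n+1)e^{C_A}\le C_A'(\eta+o(1))Z^2.$$
Consequently
$$\limsup_nP(u\leftrightarrow v,\ H_n\le\eta h_n)\le O(1/A)+C_A''\eta.$$
Take $A$ large and then $\eta$ small.

**Simple graphs.** For $\tau>3$ we have $\sum d_j^2=O(\ell)$. By Janson [11], this implies that $G$ is simple with probability bounded away from 0. Given that $G$ is simple, it is uniform. So both bounds transfer. ∎

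## 8. Proof of Theorem 2

Here $2<\tau\le3$. Put
$$q=q_*(\log n)^{3/(\tau-2)},\qquad p=\pi(q),\qquad N=\lfloor\ell q_*/\log n\rfloor.$$
By the table, $1/\psi(q)=o(N)$ and $N=o(\ell q)$. Also $\sum_j d_j^2\lesssim q_*^{-2}\log n$, so (14) tends to 0. By Lemma 8, with high probability the first $N$ Prim steps from $u$ and from $v$ are disjoint and agree with those on two independent trees.

**Reduction to the trees.** Let $I$ be the number of edges with weight at most $p$. It is binomial and independent of the slot assignment. So the results of Sections 4 and 5 apply at level $I$, conditionally on $I$. Since $mp\,\varepsilon(q)^2\gtrsim\Lambda(q)\to\infty$, Chebyshev's inequality and (2) give $q_I\in[q/2,2q]$ with high probability.

Outside an event of probability $O(1/A)+o(1)$, the following hold.

- By (11), each graph run exhausts its component or enters $\mathcal C_I$ within $N/2$ steps. In the second case it stays in $\mathcal C_I$ until step $N$, by (8).
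- By part 2 of Lemma 9, each tree run exhausts its tree or enters an infinite $p$-cluster within $N/2$ steps.
- By (15), $u,v\notin\mathcal C_I$.

So $u\leftrightarrow v$ holds exactly when both trees are infinite. In that case, in the graph and in the tree, the entry edge is the last edge of weight greater than $p$ in the first $N$ steps. Hence $d_T(u,\mathcal C_I)$ and $d_T(v,\mathcal C_I)$ equal the two depths $\Gamma_q$ and $\Gamma_q'$.

The paths from $u$ and $v$ to $\mathcal C_I$ are disjoint, so $H_n\ge\Gamma_q+\Gamma_q'$. For the upper bound, use Proposition 7 and $\int_{q_*}^{2q}ds/(s\varepsilon(s))\lesssim h_n\log\log n$. Since $A$ is arbitrary, part 3 of Lemma 9 shows that, conditionally on $u\leftrightarrow v$, there is a coupling with
$$H_n=S_q+S_q'+O_P(h_n\log\log n),\tag{16}$$
where $S_q'$ is an independent copy of $S_q$.

By (2), $\varphi'/\varphi=(1-\varepsilon)/s$. Therefore
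$$ES_q=\int_q^{\bar q}\frac{1-\varepsilon}\varepsilon\,\frac{ds}s,\qquad\operatorname{Var}S_q=\int_q^{\bar q}\frac{(1-\varepsilon)(2-\varepsilon)}{\varepsilon^2}\,\frac{ds}s.\tag{17}$$
On $[q,\sqrt q]$ the intensity $d\log\varphi$ has mass of order $\log n$, and $1/\varepsilon\asymp h_n$. On all of $[q,\bar q]$ we have $1/\varepsilon\lesssim h_n$. Thus
$$ES_q\asymp h_n\log n,\qquad \operatorname{Var}S_q\asymp h_n^2\log n,$$
and the third cumulant of $S_q$ is $O(h_n^3\log n)$.

Expanding the compound Poisson characteristic function shows that $S_q$ is asymptotically normal. The error in (16) is of smaller order than its standard deviation. This proves the orders stated in Theorem 2. It remains to evaluate (17) under (1).

**The constants.** Put $r=1/(\tau-1)\in[1/2,1)$ and $f(y)=yP(\mathrm{Poi}(y)\ge2)$. The function $f$ is increasing, $f(y)\asymp\min(y,y^3)$, and $yf'(y)\le3f(y)$.

The bound $d_{TV}(\mathrm{Bin}(k,s),\mathrm{Poi}(ks))\le s\min(1,ks)$ of Barbour and Hall [5] gives
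$$\big|P(\mathrm{Bin}(d-1,s)\ge2)-P(\mathrm{Poi}(ds)\ge2)\big|\le 2s\min(1,ds).$$
Hence, for $s\in[q_*,1]$,
$$\ell s\psi(s)=\sum_jf(sd_j)+O\big(\ell s^2\varphi(s)\big).$$

Let $w=ns^{\tau-1}=(s/q_*)^{\tau-1}\in[1,n]$. Decrease $\gamma$ so that $r+\gamma<1<3r-\gamma$. By (1),
$$f(sd_j)=f\big(\kappa(w/j)^r\big)\big(1+O(j^{-\gamma}+(j/n)^\gamma)\big).$$
Moreover $\sum_{j\ge1} f(\kappa(w/j)^r)j^{\pm\gamma}\lesssim w^{1\pm\gamma}$. Comparing the monotone main sum with an integral gives
$$\sum_jf(sd_j)=w\Big(\int_0^\infty f(\kappa x^{-r})\,dx+O\big(w^{-\gamma}+(w/n)^\gamma\big)\Big).$$

So there are $c_n\asymp1$ and a small $\gamma'>0$ such that, with $\omega(s)=s^{\gamma'}+(q_*/s)^{\gamma'}$,
$$\psi(s)=c_ns^{\tau-2}\big(1+O(\omega(s))\big).$$
Insert this in the identity $\varphi(s)/s=\varphi(1)+\int_s^1\psi(y)y^{-2}dy$. We obtain
$$\frac1{\varepsilon(s)}=\begin{cases}\dfrac1{3-\tau}+O(\omega(s)),&2<\tau<3,\\[2mm]\big(\log(1/s)+O(1)\big)\big(1+O(\omega(s))\big),&\tau=3.\end{cases}$$

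Now $\int_{q_*}^1\omega(s)\,ds/s=O(1)$ and $\log(1/q)=\frac{\log n}{\tau-1}+O(\log\log n)$. For $2<\tau<3$, (17) becomes
$$ES_q=\frac{\tau-2}{(\tau-1)(3-\tau)}\log n+O(\log\log n),\qquad\operatorname{Var}S_q\sim\frac{\tau-2}{(3-\tau)^2}\log n.$$
For $\tau=3$, it becomes
$$ES_q=\tfrac18\log^2n+O(\log n\log\log n),\qquad\operatorname{Var}S_q\sim\tfrac1{12}\log^3n.$$
In both cases $2ES_q=\mu_n+o(\sigma_n)$ and $2\operatorname{Var}S_q\sim\sigma_n^2$. With (16), this proves Theorem 2. ∎

## References

1. L. Addario-Berry, N. Broutin, C. Goldschmidt, G. Miermont. The scaling limit of the minimum spanning tree of the complete graph. *Ann. Probab.* 45 (2017).
2. L. Addario-Berry, N. Broutin, B. Reed. Critical random graphs and the structure of a minimum spanning tree. *Random Structures Algorithms* 35 (2009).
3. L. Addario-Berry, S. Sen. Geometry of the minimal spanning tree of a random 3-regular graph. arXiv:1810.03802.
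4. O. Angel, J. Goodman, F. den Hollander, G. Slade. Invasion percolation on regular trees. *Ann. Probab.* 36 (2008).
5. A. D. Barbour, P. Hall. On the rate of Poisson convergence. *Math. Proc. Cambridge Philos. Soc.* 95 (1984).
6. G. Berzunza Ojeda, C. Holmgren. Invariance principle for fragmentation processes derived from conditioned stable Galton–Watson trees. arXiv preprint (2020).
7. S. Bhamidi, S. Sen. Geometry of the minimal spanning tree in the heavy-tailed regime: new universality classes. arXiv:2009.10696.
8. L. A. Braunstein, S. V. Buldyrev, R. Cohen, S. Havlin, H. E. Stanley. Optimal paths in disordered complex networks. *Phys. Rev. Lett.* 91 (2003).
9. N. Broutin, J.-F. Marckert. A new encoding of coalescent processes: applications to the additive and multiplicative cases. *Probab. Theory Related Fields* 166 (2016).
10. R. Gündlach, R. van der Hofstad. Invasion percolation on power-law branching processes. arXiv:2208.07827.
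11. S. Janson. The probability that a random multigraph is simple. *Combin. Probab. Comput.* 18 (2009).
12. S. Janson. Susceptibility of random graphs with given vertex degrees. *J. Comb.* 1 (2010).
13. R. C. Prim. Shortest connection networks and some generalizations. *Bell System Tech. J.* 36 (1957).
14. M. Michelen, R. Pemantle, J. Rosenberg. Invasion percolation on Galton–Watson trees. *Electron. J. Probab.* 24 (2019).
15. O. Safsafi. The diameter of the minimum spanning tree of the complete graph with inhomogeneous random weights. arXiv:2012.01664.
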